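\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Arg}{Arg}

\begin{document}

\title[Pinch-off profiles for the slender jet model]
{Self-similar pinch-off profiles for the slender jet model of a viscous liquid thread}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional model of a thin liquid thread subject to surface tension, viscosity and inertia. Its breakup is believed to follow an asymmetric self-similar profile, computed by Eggers in 1993, which Brenner, Lister and Stone predicted to be the first of an infinite family. We prove that an asymmetric analytic profile exists in a window of parameters containing Eggers' numerical values, and that there are infinitely many analytic profiles. In particular, smooth solutions of the model can pinch off in finite time. The proof is a two-sided shooting argument and uses no computer assistance.
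\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the existence of self-similar solutions describing the breakup of a viscous liquid thread. We also determine the shape of the solutions that we construct.

When a drop detaches from a nozzle, it hangs from a neck whose radius goes to zero in finite time. The neck is long and thin, so the axisymmetric Navier--Stokes equations with a free surface can be formally reduced to a system in one space variable (see \cite{ED,E93,EF}). If $h(z,t)>0$ is the radius of the thread and $v(z,t)$ its axial velocity, then at leading order and in suitable units
\begin{equation}\label{jet}
\left\{\begin{aligned}
&h_t+vh_z+\tfrac12hv_z=0,\\
&v_t+vv_z=\frac{h_z+3(h^2v_z)_z}{h^2}.
\end{aligned}\right.
\end{equation}
This is the \emph{slender jet model}. Inertia, surface tension and viscosity are in balance for solutions of the form
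\begin{equation}\label{ansatz}
h=(t_0-t)\,\phi(\xi),\qquad v=\frac{\psi(\xi)}{\sqrt{t_0-t}},\qquad \xi=\frac z{\sqrt{t_0-t}},
\end{equation}
and \eqref{jet} then becomes
\begin{equation}\label{sys}
\left\{\begin{aligned}
\left(\psi+\tfrac\xi2\right)\phi'&=\left(1-\tfrac12\psi'\right)\phi,\\
\tfrac12\psi+\left(\psi+\tfrac\xi2\right)\psi'&=\frac{\phi'+3(\phi^2\psi')'}{\phi^2}.
\end{aligned}\right.
\end{equation}
The singularity should be confined to $z=0$. We therefore call \emph{profile} a real analytic solution of \eqref{sys} on $\mathbb R$ such that $\phi>0$ and
\begin{equation}\label{far}
\xi^{-2}\phi(\xi)\to a_\pm\in(0,+\infty),\qquad
\xi\psi(\xi)\to b_\pm\in\mathbb R\qquad\text{as }\xi\to\pm\infty .
\end{equation}
By the first equation, $\phi^2(\psi+\xi/2)$ is increasing. So a profile has exactly one \emph{stagnation point} $\xi_0$, where $\psi+\xi/2$ vanishes and \eqref{sys} is singular. If the profile is symmetric ($\phi$ even and $\psi$ odd), then $\xi_0=0$.

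Eggers \cite{E93,E95} found numerically an asymmetric profile with $\xi_0\approx-1.57$ and $\phi(\xi_0)\approx0.0304$. It has become the standard description of drop pinch-off. Brenner, Lister and Stone \cite{BLS} computed further profiles with thinner necks and predicted that there are infinitely many.

Much less has been proved. When inertia is neglected, the similarity equations can be integrated (Papageorgiou \cite{P}), and breakup in finite time was established by Renardy \cite{R}. With inertia, Constantin, Drivas, Nguyen and Pasqualotto \cite{CDNP} showed that periodic solutions of \eqref{jet} remain smooth as long as $h$ stays away from zero. This does not say whether $h$ can vanish. We know of no proof that \eqref{sys}--\eqref{far} has a solution, not even a computer-assisted one of the kind recently given for other similarity equations (for instance in \cite{DF}).

We prove the following.

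\begin{thm}\label{main}
\begin{enumerate}
\item[(i)] There is a profile such that
\[
\xi_0<0\qquad\text{and}\qquad \tfrac1{33}<\phi(\xi_0)<\tfrac1{18}.
\]
In particular, it is not symmetric.
\item[(ii)] There are infinitely many profiles. More precisely, for every $\varepsilon>0$ there is a profile with $\phi(\xi_0)<\varepsilon$.
\end{enumerate}
\end{thm}

By \eqref{ansatz}, each profile gives an analytic solution of \eqref{jet} on $\mathbb R\times(-\infty,t_0)$ whose minimal radius is proportional to $t_0-t$. For $\pm z>0$, $h\to a_\pm z^2$ and $v\to b_\pm/z$ as $t\to t_0$. Thus the thread breaks in finite time, at a single point.

The strategy comes from the work of Esteban and Rota Nodari \cite{ERN} on a mean-field model for nucleons, which builds on that of Cazenave and V\'azquez \cite{CV}. In \cite{ERN} one shoots from a singular point, with a parameter confined to a bounded interval. The difficulty lies at the end of the interval, and it is resolved by passing to the limit towards a conservative system and comparing an explicit solution of that system with a barrier. Here the intervals are bounded by the values $\phi(\xi_0)=1/(15j-12)$, at which the Taylor series at $\xi_0$ breaks down, as observed in \cite{BLS}. The conservative system is the one solved in \cite{P}, in which the tension of the thread is constant. Shooting between such resonant values has also been used for imploding gases \cite{MRRS,BCG}.

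The new difficulty is that we must shoot in both directions at once. We do this with an intersection number. For (ii), we show that if there were only finitely many profiles, certain polynomials attached to the resonances would have more real zeros than their size allows.

The paper has three more sections. Section \ref{aux} introduces the shooting parameters and classifies the solutions of \eqref{sys}. Theorem \ref{main} is proved in Section \ref{ex}. In Section \ref{qual} we describe the shape of the profiles, compare our result with the computations, and indicate what remains open.

\section{Shooting parameters and auxiliary results}\label{aux}

We use the notation
\[
w=\psi+\tfrac\xi2,\qquad y=\psi',\qquad n=\frac1\phi,\qquad
p=\frac{\phi'}\phi,\qquad H=\tfrac12\psi+wy .
\]
The system \eqref{sys} is equivalent to
\begin{equation}\label{wp}
w'=\tfrac52-2pw,\qquad 6wp'=(n-3)p-H ,
\end{equation}
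and also to
\begin{equation}\label{y}
y=2-2pw,\qquad 3y'=H-p(n+6y).
\end{equation}
In particular,
\begin{equation}\label{y0}
6wy'=w\psi-2n\qquad\text{wherever }y=0 .
\end{equation}
The mass $M=\frac25\phi^2w$, the tension $T=\phi+3\phi^2y$ and the energy $E=n+w\psi-\frac12\psi^2-3y$ satisfy
\begin{equation}\label{MTE}
M'=\phi^2,\qquad T'=\phi^2H,\qquad E'=6py .
\end{equation}

A \emph{germ} is an analytic solution of \eqref{sys}, with $\phi>0$, near a point $\xi_0$ where $w=0$. Note that $y(\xi_0)=2$. We set $\eta=\xi-\xi_0$, $\phi_0=\phi(\xi_0)$, and define $\beta$, $k$ and $c_m$ by
\[
\beta=\psi(\xi_0)=-\frac{\xi_0}2,\qquad n_0=\frac1{\phi_0}=15k-12,\qquad
\ell=\log\frac\phi{\phi_0}=\sum_{m\ge1}c_m\eta^m .
\]
Let $\G$ be the set of germs with $k\ge2$, endowed with a metric for the termwise convergence of $(k,\beta,c_1,c_2,\dots)$. The reflection $(\phi,\psi)\mapsto(\phi(-\cdot),-\psi(-\cdot))$ sends a germ $\gamma$ to a germ $\gamma^*$ with parameters $k$, $-\beta$ and $(-1)^mc_m$.

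We continue each germ to the right of $\xi_0$, on a maximal interval. There $M>0$, hence $w>0$. Let $\G_\pm$ be the set of germs whose continuation enters the region $\A_\pm$, where
\[
\A_+=\{\psi>0,\ y>2\},\qquad \A_-=\{\psi<0,\ y<0\},
\]
and let $\G_0=\G\setminus(\G_+\cup\G_-)$.

\begin{prop}\label{tri}
The sets $\G_+$ and $\G_-$ are open and disjoint. Every germ of $\G_0$ extends to $[\xi_0,+\infty)$, and
\begin{equation}\label{right}
\xi^{-2}\phi\to a\in(0,+\infty),\qquad \xi\psi\to b\in\mathbb R,\qquad y\to0
\qquad\text{as }\xi\to+\infty .
\end{equation}
Hence $\gamma$ extends to a profile if both $\gamma$ and $\gamma^*$ belong to $\G_0$.
\end{prop}

The proof takes three lemmas. We start with the local problem, into which we insert a parameter $\delta\ge0$. Given $\ell$ with $\ell(0)=0$, put
\[
p=\ell',\qquad n=n_0e^{-\ell},\qquad
w=\tfrac52e^{-2\ell}\int_0^\eta e^{2\ell},\qquad y=2-2pw ,
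\]
so that $w'=\frac52-2pw$, and consider the equation
\begin{equation}\label{delta}
6wp'=(n-3)p-\frac{\delta\beta}2-\delta^2\left(\frac w2-\frac\eta4+wy\right).
\end{equation}
Germs correspond to $\delta=1$, and if $\ell$ comes from a germ, then $\ell(\delta\,\cdot)$ solves \eqref{delta}. For $\delta=0$ the tension $T$ is constant, and we call this case the \emph{conservative system}.

Comparing powers of $\eta$ in \eqref{delta} gives relations
\begin{equation}\label{rec}
(k-m)\,c_m=F_m(k,\beta,\delta,c_1,\dots,c_{m-1}),\qquad m\ge1,
\end{equation}
where the $F_m$ are polynomials. For $\delta=1$,
\begin{equation}\label{F}
F_1=\frac\beta{30},\qquad F_2=\frac{6+n_0c_1^2}{30},\qquad
F_3=\frac{c_1}{45}\left((3n_0-30)c_2-\frac{n_0}2c_1^2-\frac{75}4\right).
\end{equation}

\begin{lem}\label{loc}
Let $j\ge2$ be an integer, and let $(k,\beta,\delta,c_1,\dots,c_j)$ range over a compact set on which $k<j+1$ and \eqref{rec} holds for $m\le j$. Then \eqref{delta} has a unique analytic solution with these first coefficients. It is defined in a fixed disc, where it depends continuously on the parameters.
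\end{lem}

\begin{proof}
We work in the algebra of series with norm $\|\sum p_m\eta^m\|=\sum|p_m|\rho^m$. We can write $w=\frac52\eta(1+\eta A_1[p])$ and $n=n_0(1+\eta A_2[p])$, where $A_1$ and $A_2$ are bounded and Lipschitz on any given ball, uniformly for small $\rho$. After multiplication by $\eta/(6w)$, \eqref{delta} reads
\[
\eta p'-(k-1)p=-\frac{\delta\beta}{30}+\eta\,\mathcal F[p],
\]
where $\mathcal F$ has the same properties. Define $\mathcal K\eta^m=\eta^m/(m+1-k)$ for $m\ge j$ and $\mathcal K\eta^m=0$ for $m<j$. Since the first $j$ relations hold, the equation is equivalent to
\[
p=\sum_{m\le j}mc_m\eta^{m-1}+\mathcal K\big(\eta\mathcal F[p]\big).
\]
For small $\rho$ the right-hand side is a uniform contraction of a large ball.
\end{proof}

So if $k>2$ is not an integer, each $\beta$ determines exactly one germ $\gamma(k,\beta)$. If $j\ge2$ is an integer and $|k-j|<1$, then $c_1,\dots,c_{j-1}$ are continuous functions of $(k,\beta)$, and germs are in one-to-one correspondence with the solutions $(k,\beta,c_j)$ of
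\begin{equation}\label{res}
(k-j)\,c_j=P_j(k,\beta).
\end{equation}
Here $P_j$ is a polynomial in $\beta$ with the parity of $j$, and its coefficients are continuous in $k$. We write $P_j(\beta)=P_j(j,\beta)$. By \eqref{F},
\begin{equation}\label{P23}
P_2(\beta)=\frac{\beta^2+300}{1500},\qquad
P_3(\beta)=\frac{11\,\beta(\beta^2-300)}{1\,800\,000}.
\end{equation}

\begin{lem}\label{inv}
A solution which enters $\A_+$ or $\A_-$ stays there. If $\gamma\notin\G_-$, then $y>0$ at every zero of $\psi$ in $\{\xi\ge\xi_0\}$.
\end{lem}

\begin{proof}
In $\A_+$ we have $p<0$ and $H>0$, so $y'>0$ by \eqref{y}. To leave $\A_-$, $y$ must increase to $0$ while $\psi<0$, which \eqref{y0} forbids. If $\psi=0$ and $y\le0$ at some point, the solution enters $\A_-$ immediately afterwards; when $y=0$ this follows from \eqref{y0}.
\end{proof}

\begin{lem}\label{glob}
A germ of $\G_0$ extends to $[\xi_0,+\infty)$, and $\psi$ is bounded there.
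\end{lem}

\begin{proof}
The solution can be continued as long as $w$ stays in a compact subset of $(0,+\infty)$. Indeed, $M'/M=5/(2w)$ then controls $\phi$ and $n$, and the equation for $p$ is linear with bounded coefficients.

If $\psi<0$ throughout, then $y\ge0$. So $\beta\le\psi<0$ and $w$ increases, which proves the lemma in this case.

Otherwise $\psi>0$ from some point on, by Lemma \ref{inv}. Then $y\le2$ and $p\ge0$. So $n$ is bounded and $w$ grows at most linearly. The function $u=\psi+6p$, which is the effective velocity of \cite{BD}, satisfies
\begin{equation}\label{u}
wu'=(n-3)p-\tfrac12\psi=np-\tfrac12u .
\end{equation}
Once $\phi>1/3$, $u$ decreases and $p$ is bounded. Hence $\phi$ is bounded on bounded intervals, $w=5M/(2\phi^2)$ cannot tend to $0$ at a finite point, and the solution is global. Next, by \eqref{y},
\[
H'=\frac w3H+2y^2-y+\frac{(y-2)n}6\ge\frac w3H-C .
\]
Since $w\ge\xi/2$, if $H\ge1$ at a sufficiently large $\xi$, then $H$ grows faster than exponentially afterwards. This contradicts $H\le\frac52w$. So $H<1$ eventually, and then $\psi'<0$ whenever $\psi\ge2$.
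\end{proof}

\begin{proof}[Proof of Proposition \ref{tri}]
The first assertion follows from Lemmas \ref{loc} and \ref{inv}. For a germ of $\G_0$, Lemma \ref{glob} gives $w=\xi/2+O(1)$. Thus $M'/M=5/\xi+O(\xi^{-2})$, and $\xi^{-2}\phi$ has a finite positive limit. Substituting $p=(u-\psi)/6$ in \eqref{u}, we get
\[
u'=\big(-\xi^{-1}+O(\xi^{-2})\big)u+O(\xi^{-3}),
\]
so $\xi u$ converges. In particular $p$ is bounded and $y=O(\xi)$. Now \eqref{y} reads $3y'=(w-6p)y+O(1)$, and integrating from $+\infty$ gives $y=O(1/\xi)$. Therefore $\xi p=\xi(2-y)/(2w)\to2$, and $\xi\psi=\xi u-6\xi p$ converges.
\end{proof}

We now determine the type of the germs near the boundary of the parameter range. The barrier is the conservative solution with $k=2$. In the variables $X=e^\ell$ and $g=pw=1-y/2$, it is given by
\[
g_*(X)=\frac{(X-1)(X+4)}{X^2}.
\]

\begin{lem}\label{barrier}
Consider a solution of \eqref{delta} such that $p>0$ and $g\ge g_*(X)$ on $(0,\eta_1]$, with $X(\eta_1)=8$. Then $y<0$ and $w<\eta/2$ at $\eta_1$.
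\end{lem}

\begin{proof}
The first inequality holds because $g_*(8)>1$. Let $W=\sqrt{X-1}\,(1+4/X)^2$. We have
\[
\frac{d\log w}{d\ell}=\frac5{2g}-2\le\frac5{2g_*}-2=\frac{d\log W}{d\ell},
\]
so $w/W$ is non-increasing. Integrating $w'=\frac52-2pw$, we find at $\eta_1$
\[
w-\frac\eta2=\frac25\left(2w-\int_1^8w\,\frac{dX}X\right)
\le\frac{2w}{5W(8)}\left(2W(8)-\int_1^8W\,\frac{dX}X\right).
\]
The substitution $X=1+s^2$ shows that the last bracket equals $10\big(\frac5{16}\sqrt7-\arctan\sqrt7\big)$. This is negative, since $\frac5{16}\sqrt7<1<\frac\pi3<\arctan\sqrt7$.
\end{proof}

\begin{lem}\label{ends}
Let $j\ge2$ be an integer, and consider a sequence in $\G$ such that $k\to j$ and $\beta$ is bounded and non-positive. If $c_j\to+\infty$, the germs eventually belong to $\G_-$. If $c_j\to-\infty$, they eventually belong to $\G_+$.
\end{lem}

\begin{proof}
Take $\delta=|c_j|^{-1/j}$. Since $c_1,\dots,c_{j-1}$ are bounded, Lemma \ref{loc} shows that $\ell(\delta\,\cdot)$ converges to the solution $\hat\ell=\pm\eta^j+\dots$ of the conservative system with $k=j$. The convergence extends to compact subsets of its interval of existence. We mark with a hat the quantities attached to $\hat\ell$.

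In the case of the sign $+$, the conservation of $T$ gives
\[
\hat g=\frac{(X-1)(X+1+n_0/6)}{X^2}\ge g_*(X),
\]
because $n_0\ge18$. Since $d\log\hat w/d\hat\ell=5/(2\hat g)-2$ and $d\eta/d\hat\ell=\hat w/\hat g$, the solution reaches $X=8$ at some $\eta_1$. At the point $\delta\eta_1$, our germs satisfy
\[
y=\hat y(\eta_1)+o(1),\qquad
\psi=\beta+\delta\left(\hat w(\eta_1)-\tfrac12\eta_1+o(1)\right).
\]
By Lemma \ref{barrier}, both are eventually negative.

In the case of the sign $-$, fix a small $\eta_1>0$. At $\delta\eta_1$ we eventually have
\[
p<c_1\le0,\qquad n>n_0,\qquad\psi>\beta .
\]
These inequalities persist, because they imply $y>2$, $n'>0$ and $6wp'<(n_0-3)c_1-\beta/2=0$. So $y>2$ from then on, and the germ belongs neither to $\G_-$ nor, by \eqref{right}, to $\G_0$.
\end{proof}

\begin{lem}\label{top}
If $\beta>\sqrt{6n_0}$, the germ does not belong to $\G_-$.
\end{lem}

\begin{proof}
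Otherwise $\psi$ has a first zero $\xi_1$, and the solution avoids $\A_+$. So $p\ge0$ on $[\xi_0,\xi_1]$. Split this interval at the finitely many sign changes of $y$. The function $G=3n-\frac12\psi^2$ is non-increasing where $y\ge0$, and $E$ is non-increasing where $y\le0$. At a zero of $y$, \eqref{y0} gives $E-G=6wy'$. Hence $E\le G$ where $y$ becomes negative, and $G\le E$ where $y$ becomes positive. Since $G(\xi_0)<0$, one of $G$ and $E$ is negative at $\xi_1$. But there $\psi=0$ and $y\le0$, so both are positive.
\end{proof}

\begin{lem}\label{bottom}
If $\beta=0$, $2<k\le3$ and $c_3\ge0$, the germ belongs to $\G_-$.
\end{lem}

\begin{proof}
Let $\mu=p/w$. By \eqref{F}, its value at $\eta=0$ is $\mu_0=\frac{12}{5(n_0-18)}>0$. As long as $p>0$ we have $w\le\frac52\eta$, hence $\psi\le\frac45w$ and $H/w\le\frac{12}5-2g$. From \eqref{wp} we then obtain
\begin{align}
6w\mu'&=\mu(n-18+12g)-H/w\nonumber\\
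&\ge(\mu-\mu_0)(n-18+12g)+\mu_0\left[n-n_0+\left(\tfrac56n_0-3\right)g\right],\label{mu}\\
6\,\frac{dg}{d\ell}&=n+12-12g-\frac{H}{\mu w}.\label{g}
\end{align}

First, $\mu>\mu_0$ for small $\eta>0$. If $c_3>0$, this is because $\mu=\mu_0+\frac65c_3\eta+O(\eta^2)$. If $c_3=0$, the germ is symmetric and $\mu=\mu_0+\mu_2\eta^2+O(\eta^4)$. The terms of order $\eta^2$ in \eqref{mu} give
\[
(48-n_0)\mu_2\ge\mu_0c_2\left(\tfrac{19}6n_0-15\right)>0 .
\]

Next, as long as $\mu\ge\mu_0$ and $X\le8$, \eqref{g} yields
\[
6\,\frac{dg}{d\ell}\ge\frac{18}X+12-12g
+(n_0-18)\left[\frac1X-\left(1-\tfrac56g\right)_+\right].
\]
We have $6\,dg_*/d\ell=18/X+12-12g_*$, and $g_*\ge\frac32(1-1/X)$ for $1\le X\le8$. So the last bracket is non-negative for $g=g_*$. Since $g$ and $g_*$ vanish at $\ell=0$, the comparison principle gives $g\ge g_*$. As $\frac56n_0-3>\frac23n_0$, the square bracket in \eqref{mu} is then positive. Thus $\mu$ cannot return to $\mu_0$ while $X\le8$.

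If $X$ stayed below $8$, we would have $y<2$ throughout, and the germ would be neither in $\G_+$ nor, by \eqref{right}, in $\G_0$. If $X$ reaches $8$, the solution is then in $\A_-$ by Lemma \ref{barrier}. In both cases the germ belongs to $\G_-$.
\end{proof}

\section{Existence of profiles}\label{ex}

We now prove Theorem \ref{main}. Part (i) needs only the results of Section \ref{aux}. Part (ii) requires four more lemmas. The first two give a comparison principle for thin necks.

\begin{lem}\label{apriori}
There is $k_0\ge2$ such that, if $k\ge k_0$, $\beta\le0$ and the germ is not in $\G_-$, then $T>\frac34\phi$ on the whole interval of existence.
\end{lem}

\begin{proof}
Suppose that $\xi_2$ is the first point where $T=\frac34\phi$, that is, $y=-n/12$. Let $\xi_1<\xi_2$ be the last zero of $y$. Up to $\xi_2$ the solution avoids $\A_+$ and $\A_-$. Since $\xi_0=-2\beta\ge0$, this gives $|\psi|\le2\xi$ and $w\le\frac52\xi$ on $[\xi_0,\xi_2]$. On $[\xi_1,\xi_2]$ we have $y\le0$, $p\ge1/w$ and, by Lemma \ref{inv}, $\psi>0$. We claim that
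\begin{equation}\label{Gamma}
\Gamma:=n\xi/\psi>12\qquad\text{at }\xi_2 .
\end{equation}

Assume first that $\xi_1\ge24$. By \eqref{MTE} and \eqref{y0}, on $[\xi_1,\xi_2]$,
\[
\tfrac12\xi\psi\le E\le E(\xi_1)\le3n(\xi_1),\qquad
\big(\log(n\xi^2)\big)'=\frac{y-2}{2w}+\frac2\xi\ge\frac{y}{\xi_1}.
\]
Since $\psi(\xi_1)\le2\xi_1$, we get $n\xi^2\ge e^{-2}\xi_1^2n(\xi_1)>72\,n(\xi_1)\ge12\,\xi\psi$.

Assume now that $\xi_1<24$, and let $\xi_3=\min\{\xi_2,768\}$. Put $T_0=\phi_0+6\phi_0^2$, which is small if $k_0$ is large. By \eqref{MTE},
\[
T-T_0=\phi^2w\psi-2\int_{\xi_0}^\xi\phi^2\psi,\qquad
\int_{\xi_0}^\xi\phi^2=\tfrac25\phi^2w .
\]
So $|T-T_0|\le C\phi^2$ on $[\xi_0,\xi_3]$, with an absolute constant $C$. As $T\ge\frac34\phi$, the function $\phi$ cannot reach $2T_0$ on this interval. Consequently $\phi(\xi_1)=T(\xi_1)>T_0/2$. On the other hand, $p\ge2/(5\xi)$ gives $\phi(\xi_3)\ge(\xi_3/\xi_1)^{2/5}\phi(\xi_1)$. Hence $\xi_3<32\,\xi_1<768$, so $\xi_3=\xi_2$. At this point $\Gamma\ge n/2>1/(4T_0)>12$, and \eqref{Gamma} is proved.

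After $\xi_2$, $\psi$ stays positive by Lemma \ref{inv}. The inequalities $T\le\frac34\phi$ and $\Gamma>12$ persist. Indeed, they imply $y\le-n/12$, hence $\phi'>0$, $T'/\phi^2=H\le\frac12\psi-\frac1{24}n\xi<0$, and
\[
w(\log\Gamma)'=-1+\frac y2+\frac w\xi-\frac{wy}\psi\ge\frac{\Gamma-12}{24}.
\]
So $y$ remains negative, and the germ belongs to $\G_0$. Then $w\sim\xi/2$, and the last inequality makes $\Gamma$ blow up at a finite point. This is a contradiction.
\end{proof}

We shall use the mass $M$ as independent variable. The equations become
\begin{equation}\label{lag}
\tfrac52M\phi_M=\phi+\frac16-\frac T{6\phi},\qquad
\psi_M=F:=\frac{T-\phi}{3\phi^4},\qquad
T_M=\tfrac12\psi+\tfrac52MF .
\end{equation}

\begin{lem}\label{mono}
Let $j\ge k_0$ be an integer and let $\beta\le0$ be a zero of $P_j$. There is $c_*\in\mathbb R$ such that the germ with parameters $(j,\beta,c_j)$ belongs to $\G_+$ if $c_j<c_*$, to $\G_0$ if $c_j=c_*$, and to $\G_-$ if $c_j>c_*$.
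\end{lem}

\begin{proof}
By Lemma \ref{ends} and connectedness, some value $c_*$ gives a germ of $\G_0$. So it is enough to consider two germs $\gamma$, $\tilde\gamma$ with $c_j<\tilde c_j$ and $\tilde\gamma\notin\G_-$, and to show that $\gamma\in\G_+$.

Near $M=0$ we have $\tilde\phi-\phi\sim\alpha M^j$ with $\alpha>0$. The three equations in \eqref{lag} give successively $T-\tilde T=O(M^j)$, $\psi-\tilde\psi=O(M^{j+1})$ and $T-\tilde T=O(M^{j+2})$. The function $F$ increases with $T$, and it decreases with $\phi$ where $T>\frac34\phi$. So $F>\tilde F$ for small $M>0$, and then
\begin{equation}\label{order}
\phi<\tilde\phi,\qquad\psi>\tilde\psi,\qquad T>\tilde T .
\end{equation}
As long as \eqref{order} holds, Lemma \ref{apriori} applied to $\tilde\gamma$ gives $F>\tilde F$. So $\psi-\tilde\psi$ and $T-\tilde T$ increase, and the first equation in \eqref{lag} prevents $\phi$ from reaching $\tilde\phi$. Thus \eqref{order} holds on the common range of $M$. On this range, $\gamma$ cannot enter $\A_-$, and it is in $\A_+$ whenever $\tilde\gamma$ is.

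Suppose that $\gamma\notin\G_+$. Then $\gamma$ exists on the whole range of $\tilde\gamma$, since otherwise it would be a germ of $\G_0$ with bounded $M$. Hence $\tilde\gamma\in\G_0$, the range is $(0,+\infty)$, and $\gamma\in\G_0$. So $\psi-\tilde\psi$ tends to $0$, although it is positive and increasing.
\end{proof}

The next two lemmas concern the polynomials $P_j$.

\begin{lem}\label{lower}
For every even $j\ge2$,
\[
|P_j(0)|\ge\frac25\,\frac{(19/30)^{j/2-1}}{2\cdot4\cdots j}.
\]
In particular, $\liminf j\,|P_j(0)|^{2/j}\ge19e/30>1.72$ along the even integers.
\end{lem}

\begin{proof}
Take $\beta=0$ and $j<k<j+1$. Put $\eta=\ii s$, $w=\ii\mathsf w(s)$ and $p=\ii\mathsf p(s)$. Then $\mathsf w=\sum\mathsf w_ms^m$ and $\mathsf p=\sum\mathsf p_ms^m$ are real odd series, and \eqref{wp} becomes
\[
\mathsf w'=\tfrac52+2\mathsf p\mathsf w,\qquad
n'=n\mathsf p=3\mathsf p+6\mathsf w\mathsf p'+2\mathsf p\mathsf w^2+\tfrac52\mathsf w-\tfrac s4 .
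\]
With all integrals taken from $0$, it follows that
\[
2\mathsf w^2-n+n_0=\int\left(\tfrac{15}2\mathsf w+\tfrac s4+6\mathsf p\mathsf w^2
-3\mathsf p-6\mathsf w\mathsf p'\right).
\]
We insert this and $\mathsf w-\frac52s=2\int\mathsf p\mathsf w$ in the formula for $n\mathsf p$, and get
\begin{equation}\label{pos}
(n_0-3)\mathsf p-15s\mathsf p'=\tfrac52\mathsf w-\tfrac s4
+\mathsf p\int\left(\tfrac{15}2\mathsf w+\tfrac s4+6\mathsf p\mathsf w^2\right)+Q,
\end{equation}
where
\[
Q=12\,\mathsf p'\!\int\mathsf p\mathsf w-6\,\mathsf p\!\int\mathsf w\mathsf p'-3\,\mathsf p\!\int\mathsf p .
\]
Since $\mathsf w_1=\frac52$, we have $Q=\sum q_{abr}\,\mathsf p_a\mathsf p_b\mathsf w_r\,s^{a+b+r}$ with
\[
q_{abr}=\frac{12b}{a+r+1}-\frac{6a}{a+r}-\frac{6\cdot\mathbf 1_{r=1}}{5(a+1)}
\ge\frac{12b}{a+r+1}-\frac{8a}{a+r}\ge\frac{12(b-a)}{a+r+1}.
\]
Therefore $q_{abr}+q_{bar}\ge0$.

The coefficient of $s^m$ on the left of \eqref{pos} is $15(k-1-m)\mathsf p_m$. On the right it involves only the $\mathsf p_a$ with $a\le m-2$. By induction, the coefficients of $\mathsf p$ and $\mathsf w$ are non-negative up to order $j-1$, and
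\[
15(k-2)\mathsf p_1=6,\qquad
15(k-1-m)\mathsf p_m\ge\tfrac{19}2\mathsf p_{m-2}\quad(m=3,5,\dots,j-1).
\]
By \eqref{res}, $j\,|P_j(k,0)|=(k-j)\mathsf p_{j-1}$. We let $k\to j$ to get the bound, and the last assertion follows from Stirling's formula.
\end{proof}

We set
\[
B(k)=\sqrt{6n_0+1}=\sqrt{90k-71},
\]
and denote by $Z_j$ the number of distinct zeros of $P_j$ in $(0,B(j)]$.

\begin{lem}\label{zeros}
The polynomial $P_j$ has degree $j$. Moreover, $j/2-Z_j\to+\infty$ along the even integers.
\end{lem}

\begin{proof}
Let $x=M/\phi_0^2=\int_0^\eta e^{2\ell}$, and write $\phi=\phi_0(1+f)$ and $U=(1+f)^{-2}$ as series in $x$. Subscripts denote their coefficients. By \eqref{lag},
\[
T/\phi_0^2=n_0(1+f)+\left(6-\tfrac{15}2x\partial_x\right)(1+f)^2,\qquad
\partial_xT/\phi_0^2=\left(\tfrac12+\tfrac52x\partial_x\right)\psi .
\]
Also $\partial_x\psi=(2+\frac52x\partial_x)U$, because $\partial_x\eta=U$ and $w=\frac52xU$. Hence $f_1=\beta/(30(k-1))$ and, for $m\ge2$,
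\begin{equation}\label{frec}
(k-m)f_m=\Big(\frac m2-\frac25\Big)(f^2)_m+\frac{(5m-6)(5m-4)}{60\,m(m-1)}\,U_{m-2}.
\end{equation}
The difference $f_j-c_j$ is a polynomial in $c_1,\dots,c_{j-1}$. Letting $k\to j$, we see that $P_j(\beta)$ is the right-hand side of \eqref{frec} for $k=m=j$. By induction it has degree $j$ in $f_1$, with positive leading coefficient.

Now let $k=j$ be even, and let $\beta$ be complex with $|f_1|=100/\sqrt j$. Define $\omega_1=1$ and
\[
\omega_m=\prod_{r=2}^m\frac{\max\{r,j-r\}}{j-r}\qquad(2\le m\le j-1).
\]
The factors are at least $1$ and non-decreasing in $r$, so $\omega_a\omega_b\le\omega_{a+b-1}$. Moreover, $\omega_{j-1}=\binom{j-1}{j/2}\le2^j$. Let $\sigma=\sum_{m\ge1}\sigma_mx^m$ be the series with non-negative coefficients which solves
\[
\sigma=x+\tfrac12\sigma^2+10^{-4}x^2(1-\sigma)^{-2}.
\]
For $x=0.49$ the right-hand side maps $\sigma\in[0,0.9]$ into $[0,0.9]$. By iteration, $\sigma_m\le0.49^{-m}$.

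Let $2\le m\le j$, and suppose that $|f_a|\le\omega_a\sigma_a|f_1|^a$ for $a<m$. The factor in front of $U_{m-2}$ in \eqref{frec} is less than $\frac12$, and $\frac12|f_1|^{-2}\le10^{-4}\max\{m,j-m\}$. So the right-hand side of \eqref{frec} has modulus at most
\[
\max\{m,j-m\}\,\omega_{m-1}\sigma_m|f_1|^m .
\]
This continues the induction if $m<j$. For $m=j$ it gives
\[
|P_j(\beta)|\le j\left(\frac{2|f_1|}{0.49}\right)^j .
\]

Suppose that $2Z_j\ge j-C$ along a sequence of even integers. As a polynomial in $f_1$, $P_j$ is even, so it has at least $j-C$ zeros in the disc $|f_1|\le r_j$, where
\[
r_j^2=\frac{B(j)^2}{900(j-1)^2}=\frac{1+O(1/j)}{10j}.
\]
Jensen's inequality on the circle $|f_1|=100/\sqrt j$ yields $|P_j(0)|\le C'j\,(2r_j/0.49)^j$. Along this sequence,
\[
\limsup j\,|P_j(0)|^{2/j}\le\frac{4}{10\cdot0.49^2}<1.67,
\]
which contradicts Lemma \ref{lower}.
\end{proof}

We can now carry out the shooting. Define on $\G$ the continuous functions
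\[
R(\gamma)=\dist(\gamma,\G\setminus\G_+)-\dist(\gamma,\G\setminus\G_-),\qquad
L(\gamma)=R(\gamma^*),\qquad\Phi=R+\ii L .
\]
Thus $R$ is positive on $\G_+$, negative on $\G_-$ and zero on $\G_0$. By Proposition \ref{tri}, every zero of $\Phi$ extends to a profile.

The proof has four steps. In the first, we attach an integer to each interval $j<k<j+1$ on which $\Phi$ has no zero. In the second, we prove (i) by computing this integer at both ends of $(2,3)$. In the third, we follow it across the resonances, and in the last we prove (ii).

\medskip
\noindent\emph{Step 1.} An intersection number.

Suppose that $\Phi$ has no zero with $j<k<j+1$, and consider the path
\[
\Phi_k(\beta)=\Phi(\gamma(k,\beta)),\qquad 0\le\beta\le B(k).
\]
Its endpoints are not on the negative real axis. Indeed, $R=L$ at $\beta=0$, and $R\ge0$ at $\beta=B(k)$ by Lemma \ref{top}. Let $\Delta$ be the increment of a continuous argument along the path, and let $\Arg$ be the principal argument. The integer
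\[
I_j=\frac1{2\pi}\big(\Arg\Phi_k(B(k))-\Arg\Phi_k(0)-\Delta\big)
\]
is continuous in $k\in(j,j+1)$, so it does not depend on $k$.

This number is additive when the path is cut at points where $L\ne0$. A piece on which $R>0$ at all zeros of $L$ contributes $0$. A piece $[\beta_1,\beta_2]$ on which $R<0$ at all zeros of $L$ contributes
\begin{equation}\label{jump}
\tfrac12\big(\sgn L|_{\beta_2}-\sgn L|_{\beta_1}\big).
\end{equation}

We record two consequences of \eqref{res} and Lemma \ref{ends}, applied to the reflected germs. Let $k\to j$, with $\beta\ge0$ bounded.
\begin{enumerate}
\item[(a)] If $\beta\to\bar\beta$ and $P_j(\bar\beta)\ne0$, then $L(\gamma(k,\beta))$ eventually has the sign of $(-1)^{j+1}(k-j)P_j(\bar\beta)$.
\item[(b)] If $L(\gamma(k,\beta))=0$, then $c_j$ remains bounded. Hence a subsequence converges to a germ with $k=j$, $P_j(\beta)=0$ and $L=0$.
\end{enumerate}

\medskip
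\noindent\emph{Step 2.} Proof of Theorem \ref{main} (i).

Suppose that $\Phi$ has no zero with $2<k<3$. By \eqref{P23} and (a), $L<0$ on the whole path when $k$ is close to $2$. So $I_2=0$.

Now let $k$ be close to $3$. Since $B(3)^2=199<300$, \eqref{P23} shows that the polynomial $P_3(k,\beta)/\beta$ is negative on $[0,B(k)]$. So $c_3\ge0$ along the path. By (b), the zeros of $L$ can accumulate only at germs with $k=3$, $\beta=0$ and $c_3\ge0$. By Lemma \ref{bottom}, $R<0$ at these germs, hence at all zeros of $L$ on the path. Moreover, $L=R<0$ at $\beta=0$ by the same lemma, and $L>0$ at $\beta=B(k)$ by (a). So \eqref{jump} gives $I_2=1$, a contradiction.

Thus there is a profile with $2<k<3$, that is, $18<n_0<33$. By Lemma \ref{bottom} it has $\beta\ne0$. After a reflection if necessary, $\xi_0=-2\beta<0$.

\medskip
\noindent\emph{Step 3.} Crossing a resonance.

Suppose that (ii) is false. Then there is $K\ge k_0$ such that $\Phi$ has no zero with $k\ge K$. The symmetric germs $\gamma(k,0)$ extend continuously across each odd integer $j$, with $c_j=0$. Along this family $R=L\ne0$. For odd $j\ge K+1$, let $\tau_j$ be the constant sign of $R$ on the family for $j-1<k<j+1$. We claim that, for all integers $j\ge K+1$,
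\begin{equation}\label{cross}
I_{j-1}+I_j=\begin{cases}1&\text{if $j$ is odd and }\tau_j=-1,\\
0&\text{otherwise,}\end{cases}
\end{equation}
and that
\begin{equation}\label{count}
|I_j|\le\tfrac12(Z_j+1)\qquad\text{if $j$ is even.}
\end{equation}

By Lemma \ref{zeros}, $P_j$ has finitely many zeros $\bar\beta$ in $[0,B(j)]$. For each of them, Lemma \ref{mono} applied to $-\bar\beta$ gives exactly one germ $\gamma_{\bar\beta}$ with $k=j$, $\beta=\bar\beta$ and $L=0$. By assumption $R(\gamma_{\bar\beta})\ne0$.

Cut $[0,B(k)]$ at fixed points lying between consecutive zeros, and let $k$ be close to $j$. By (b), on the piece attached to $\bar\beta$, $R$ has the sign of $R(\gamma_{\bar\beta})$ at all zeros of $L$. This holds on both sides of $j$. If $P_j$ has no zero in $[0,B(j)]$, then $L$ does not vanish and $I_{j-1}=I_j=0$.

Consider first the zeros $\bar\beta>0$. If $R(\gamma_{\bar\beta})>0$, the piece contributes $0$. By Lemma \ref{top}, this is the case when $\bar\beta=B(j)$. If $R(\gamma_{\bar\beta})<0$, then by (a) and \eqref{jump} the piece contributes $(-1)^{j+1}\sgn(k-j)$ times half the jump of $\sgn P_j$ at $\bar\beta$. These contributions cancel in $I_{j-1}+I_j$. Since the non-zero jumps alternate in sign, the sum of the contributions on either side has modulus at most $(Z_j+1)/2$. If $j$ is even, then $P_j(0)\ne0$ by Lemma \ref{lower}, and both claims follow.

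If $j$ is odd, there remains the piece attached to $\bar\beta=0$. Let $c_*$ be given by Lemma \ref{mono} for $\beta=0$. Reflection changes the sign of $c_j$, so $\gamma_0$ has $c_j=-c_*$. The symmetric germ has $c_j=0$, so $\tau_j=\sgn c_*$. Comparing $-c_*$ with $c_*$, we get $\sgn R(\gamma_0)=\tau_j$. If $\tau_j=1$, the piece contributes $0$ on both sides. If $\tau_j=-1$, then $L<0$ at $\beta=0$, while by (a) the sign of $L$ at the other end of the piece changes with the sign of $k-j$. So the piece contributes $1$ on one side and $0$ on the other. This proves \eqref{cross}.

\medskip
\noindent\emph{Step 4.} Proof of Theorem \ref{main} (ii).

Let $j$ be even and large. Since $P_j(0)\ne0$, the coefficient $c_j$ of $\gamma(k,0)$ tends to $+\infty$ on one side of $j$ and to $-\infty$ on the other. By Lemma \ref{ends}, $\tau_{j+1}=-\tau_{j-1}$. On the other hand, \eqref{cross} gives $I_{j+2}=I_j-1$ if $\tau_{j+1}=-1$, and $I_{j+2}=I_j$ if $\tau_{j+1}=1$. Hence
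\[
I_j=-\frac j4+O(1)
\]
along the even integers. By \eqref{count}, $Z_j\ge j/2-O(1)$, which contradicts Lemma \ref{zeros}. So there are profiles with arbitrarily large $k$, and for them $\phi(\xi_0)=1/(15k-12)$ is arbitrarily small. \hfill$\square$

\section{Qualitative properties and comparison with computations}\label{qual}

Each of our profiles describes a single neck.

\begin{prop}
For the profiles constructed in Section \ref{ex}, $\phi$ has exactly one critical point, which is its minimum.
\end{prop}

\begin{proof}
Consider a germ of $\G_0$. By \eqref{wp} and \eqref{y},
\[
6wp'=(n-3+2w^2)\,p-\tfrac12(\psi+4w).
\]
The function $\psi+4w$ increases while $\psi<0$, and it is positive afterwards by Lemma \ref{inv}. So there is $\xi_1\ge\xi_0$ such that it is negative on $(\xi_0,\xi_1)$ and positive on $(\xi_1,+\infty)$. Moreover, $\xi_1=\xi_0$ if and only if $\beta\ge0$.

If $p\le0$ at a point $\xi\ge\xi_1$ other than $\xi_0$, then $p<0$ afterwards, contrary to \eqref{right}. On $(\xi_0,\xi_1)$ we have $p'>0$ at each zero of $p$. Finally, $p(\xi_0)$ has the sign of $\beta$. Hence $p$ has exactly one zero in $(\xi_0,+\infty)$ if $\beta<0$, and none if $\beta\ge0$. We conclude by applying this to $\gamma$ and $\gamma^*$.
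\end{proof}

Eggers' numerical values correspond to $k\approx2.99$ and $\beta\approx0.78$. They lie in the region used in Step 2, close to the corner $(k,\beta)=(3,0)$ from which the intersection number comes. The next profile in \cite{BLS} has minimal radius about $0.0108$, which corresponds to $k$ close to $7$. This agrees with Step 4, where one resonance in four contributes to the count.

Several questions remain open. We have not proved uniqueness for $2<k<3$, so the identification of the profile in (i) with the computed one rests on numerical evidence. We have proved asymmetry only for this first profile, and we have not located the others. Stability is not addressed, and neither is pinch-off from periodic data. Finally, our results concern the model \eqref{jet} and not the free-surface Navier--Stokes equations from which it is derived.

\end{document}
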